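\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\DD}{DD}
\DeclareMathOperator{\Met}{Met}

\begin{document}
\title{Balanced Euclidean Embeddings and Ricci Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Map a closed Riemannian manifold to Euclidean space by the first $N$ eigenfunctions of an associated Schr\"odinger operator, each with its Boltzmann weight. We call the metric balanced if this map is a homothety into the unit sphere. Such maps are critical points of the von Neumann entropy of their center of mass, corrected by a volume term. We prove a Riemannian analogue of Donaldson's theorem on balanced projective embeddings. Every smooth semiclassical limit of balanced metrics is a Ricci soliton. Conversely, every nondegenerate Ricci soliton is the limit of an essentially unique family of balanced metrics. This applies to all negatively curved Einstein manifolds of dimension at least three. Perelman's entropy is the first correction to the Weyl law for the partition function, which increases under a natural iteration.
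\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Let $M$ be a closed connected manifold of dimension $n\ge2$. Potash \cite{Potash} defined \emph{Riemannian Bergman metrics} as the pullbacks of the Euclidean metric $g_E$ by bases of a sum of Laplace eigenspaces, and showed that they are dense in the space $\Met(M)$ of all metrics. His stated hope was that they would play the role that Bergman metrics play in K\"ahler geometry, where Donaldson used them to relate canonical metrics to balanced embeddings.

This paper establishes such a relation. We define a balancing condition for maps $M\to S^{N-1}$ which makes no reference to curvature, and we show that its semiclassical limit is the Ricci soliton equation. The main result, Theorem \ref{ExistThm}, is that this limit can be reversed. Near a nondegenerate Einstein metric or Ricci soliton there are metrics which are embedded \emph{exactly} isometrically in a sphere by finitely many of their own eigenfunctions. No symmetry or complex structure is assumed.

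\subsection{Context}
Let $L\to X$ be an ample line bundle. An embedding $X\subset\mathbb{CP}^{N-1}$ by a basis of $H^0(L^k)$ has a center of mass $\rho=\int_X zz^*/|z|^2$, the integral being taken against the induced volume normalized to have mass one. The embedding is \emph{balanced} if $\rho=I/N$. Donaldson \cite{Donaldson1} proved two things. Smooth limits of balanced metrics as $k\to\infty$ have constant scalar curvature. If the automorphism group is discrete, then a K\"ahler metric of constant scalar curvature in $c_1(L)$ is such a limit. Balanced metrics are also the fixed points of an iteration along which a natural functional is monotone \cite{Donaldson2}.

The condition $\rho=I/N$ says that the von Neumann entropy $-\Tr\rho\log\rho$ is as large as possible. It is in this form that we carry the definition over to real manifolds.

\subsection{Setup}
Fix a smooth positive probability measure $\mu$ on $M$. For a metric $g$ define $f=f_g$ by $dV_g=e^f d\mu$. Let $\Delta_g$ be the non-negative Laplace--Beltrami operator and let
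\[\Delta=\Delta_g+\langle\nabla f,\nabla\,\cdot\,\rangle\]
be the weighted Laplacian, whose quadratic form is $\int|d\phi|_g^2\,d\mu$. Kernels and $L^2$ products always refer to $\mu$, and $\Div_\mu$ is the weighted divergence. For $\lambda\in\R$ put
\[\W_\lambda(g)=\int_M\big(\Scal+|\nabla f|^2+2\lambda f\big)\,d\mu,\qquad E_\lambda(g)=\Ric+\nabla^2f-\lambda g.\]
Up to normalization, $\W_\lambda$ is Perelman's $\mathcal F$-functional if $\lambda=0$, his $\W$-entropy if $\lambda>0$ \cite{Perelman}, and the expander entropy of \cite{FIN} if $\lambda<0$. Its first variation in the direction $h$ is $-\int\langle E_\lambda,h\rangle d\mu$.

We call $g_0$ a \emph{soliton} with constant $\lambda$ if $E_\lambda(g_0)=0$. By \cite{Perelman} every closed Ricci soliton is of this form for a suitable $\mu$. For an Einstein metric, $\mu$ is the normalized volume. Let $\cD$ be the linearization of $E_\lambda$ at a soliton $g_0$. Since $\W_\lambda$ is invariant under $\mu$-preserving diffeomorphisms, $\cD$ is symmetric and vanishes on
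\[\cO=\{\Lie_Xg_0\ ;\ \Div_\mu X=0\}.\]
The soliton is \emph{nondegenerate} if $\ker\cD=\cO$. Killing fields are allowed.

\subsection{Previous Results}
Takahashi \cite{Takahashi} showed that an orthonormal basis of a nonconstant eigenspace of an isotropy irreducible space is a homothety into a sphere. For a general metric, eigenfunction maps are only asymptotically isometric. This was proved for the heat kernel by B\'erard, Besson and Gallot \cite{BBG}, who found the Einstein tensor in the first correction, and for sharp spectral cutoffs by Zelditch \cite{Zelditch}. Wang and Zhu \cite{WangZhu} perturb the heat kernel embedding to an exact isometry, at the price that its coordinates are no longer required to be eigenfunctions. Gigli and Mantegazza \cite{GM} use the heat kernel to construct a curve of metrics tangent to the Ricci flow.

The closest variational problem is that of El Soufi and Ilias \cite{EI}, who characterized the critical metrics of the heat trace and gave homogeneous examples. That heat traces approximate curvature integrals is the principle behind the spectral action \cite{CC}. The issue in Theorem \ref{ExistThm} is whether a critical point of the curvature integral gives rise to an exact critical point of the spectral functional. We know of no earlier theorem of this kind for general Einstein metrics. On Fano manifolds, K\"ahler--Ricci solitons and a version of Perelman's entropy have been quantized using holomorphic sections \cite{BW,Ioos,Hisamoto}.

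\subsection{Balanced Bergman Metrics}
A \emph{level} is a triple $(t,\kappa,N)$ with $t,\kappa>0$ and $N$ a positive integer. To a metric $g$ we attach the operator
\[P=P(g)=t\Delta+\kappa f,\]
with eigenvalues $b_1<b_2\le\cdots$ and real orthonormal eigenfunctions $\phi_j$. Define
\[Z=\sum_{j\le N}e^{-b_j},\qquad \Psi=Z^{-1/2}\big(e^{-b_1/2}\phi_1,\dots,e^{-b_N/2}\phi_N\big):M\to\R^N.\]
We say that $g$ \emph{has a gap} if $b_N<b_{N+1}$. In that case $\Psi$ is well defined up to an orthogonal transformation.

\begin{defn}
A metric $g$ with a gap is \emph{balanced} of level $(t,\kappa,N)$ if
\[|\Psi|\equiv1\qquad\text{and}\qquad \Psi^*g_E=\frac{\kappa}{2t}\,g .\]
\end{defn}

Equivalently (Lemma \ref{GradLem}), $g$ is a critical point of $Z$, or a fixed point of
\[T(g)=\frac{2t}{\kappa}\,\frac{\Psi^*g_E}{|\Psi|^2}.\]

There is also an extrinsic description, in which no operator appears. For an immersion $u:M\to S^{N-1}$ spanning $\R^N$, put
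\begin{equation}\label{EntropyEq}
\rho=\int_M u\otimes u\,d\mu,\qquad
\cS_\kappa(u)=-\Tr\rho\log\rho-\kappa\int_M\log\frac{dV_{u^*g_E}}{d\mu}\,d\mu .
\end{equation}
This is the quantum entropy of the center of mass minus $\kappa$ times the classical entropy of $\mu$ on the image. By Proposition \ref{EntropyProp}, the coordinates of a critical point of $\cS_\kappa$ are automatically eigenfunctions, and the balanced maps $\Psi$ are exactly the critical points that use the first $N$ of them. This last requirement corresponds to the use of a complete linear system in K\"ahler geometry.

We call a family of levels \emph{semiclassical} if
\[t\to0,\qquad \tfrac12\le\kappa\le2,\qquad \frac{tN^{2/n}}{|\log t|}\to\infty .\]

\subsection{Summary of Results}
Our first result identifies the semiclassical limit.

\begin{theorem}\label{LimitThm}
Along a semiclassical family of levels with $\kappa=1-\lambda t/3$ we have
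\[(4\pi t)^{n/2}Z=1+\frac t6\,\W_\lambda(g)+O(t^2),\qquad T(g)=g-\frac t3\,E_\lambda(g)+O(t^2)\]
in $C^\infty$, uniformly for bounded $\lambda$ and for $g$ in a compact subset of $\Met(M)$.

If a sequence of balanced metrics of arbitrary semiclassical levels converges in $C^\infty$ to a metric $g_0$, then $\lambda=\lim3(1-\kappa)/t$ exists and $g_0$ is a soliton with constant $\lambda$.
\end{theorem}

The main theorem is the converse.

\begin{theorem}\label{ExistThm}
Let $g_0$ be a nondegenerate soliton with constant $\lambda$, and put $\kappa=1-\lambda t/3$. Let $\omega(t)\le1/t$ be any function with $\omega(t)/|\log t|\to\infty$ as $t\to0$. Then for all small $t$ there are an integer $N\asymp(\omega(t)/t)^{n/2}$ and a smooth metric $g_t$ such that
\begin{enumerate}
\item[(i)] $g_t$ is balanced of level $(t,\kappa,N)$, and $\Psi:M\to S^{N-1}$ is an embedding;
\item[(ii)] $g_t=g_0+O(t)$ in $C^\infty$.
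\end{enumerate}
If $g_t'$ are balanced metrics of the same levels which converge to $g_0$ in $C^\infty$, then for small $t$ the metrics $g_t'$ and $g_t$ differ by a $\mu$-preserving diffeomorphism.
\end{theorem}

The hypothesis holds for every Einstein metric of negative sectional curvature in dimension $n\ge3$ (Corollary \ref{EinsteinCor}). In particular every closed hyperbolic manifold of such dimension is a limit of balanced submanifolds of spheres. No stability under the Ricci flow is required.

Finally, the iteration of $T$ is monotone at every level.

\begin{theorem}\label{MonoThm}
Suppose that $g$ has a gap and that $\Psi$ is an immersion, and let $g'=T(g)$. Then
\[\log Z(g')-\log Z(g)\ \ge\ \frac\kappa2\int_M\big(\tr_gg'-n-\log{\det}_gg'\big)|\Psi|^2d\mu\ \ge\ 0,\]
and $Z(g')=Z(g)$ if and only if $g$ is balanced.
\end{theorem}

\subsection{Analogy and Motivation}
The parameter $1/t$ corresponds to the power of the line bundle. In the K\"ahler case the scalar curvature is the first correction to the Bergman density. Here the first correction to the density of states is Perelman's weighted scalar curvature, see \eqref{DensityEq}. By Theorem \ref{LimitThm}, $T$ is to first order a step of length $t/6$ in Perelman's gradient flow $\partial_\tau g=-2E_\lambda(g)$. So Theorem \ref{MonoThm} is an exact counterpart, with finitely many states, of his monotonicity formula. He suggested a statistical origin for his entropy in \cite[\S5]{Perelman}; see \cite{Lin} for an approach through determinants.

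Two limits of the results should be noted. First, a balanced metric is a Bergman metric for its own operator $P(g)$, whereas \cite{Potash} uses the eigenfunctions of a fixed reference metric. Second, we do not treat degenerate solitons. These include all Ricci-flat metrics, because of scaling.

The plan of the proof of Theorem \ref{ExistThm} is Donaldson's: solve the equation to all orders in $t$, then apply an inverse function theorem with polynomial bounds. The linear theory is different, because the Hessian of $Z$ is indefinite, with infinitely many eigenvalues of each sign. A zero of its symbol at a frequency of order $t^{-1/2}$ would produce resonances which the nondegeneracy of $g_0$ does not control. The key computation, Lemma \ref{SymbolLem}, shows that the only degeneracy at nonzero frequency is the one forced by diffeomorphism invariance.

\subsection{Outline}
Section \ref{EquationSection} derives the balancing equation and its variational descriptions. Section \ref{AsymptoticsSection} proves Theorem \ref{LimitThm}. In \S\ref{LinearSection} we invert the linearized equation uniformly in $t$, and in \S\ref{ExistSection} we prove Theorem \ref{ExistThm}. Theorem \ref{MonoThm} is proved in \S\ref{TSection}, and \S\ref{EinsteinSection} treats Einstein manifolds.

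\section{The Balancing Equation}\label{EquationSection}

As in \cite{Potash}, write $\DD K=d_x\otimes d_yK(x,y)|_{x=y}$. For $N\le\infty$ put
\[K_N(x,y)=\sum_{j\le N}e^{-b_j}\phi_j(x)\phi_j(y),\qquad k_N(x)=K_N(x,x),\]
\[G_N(g)=(4\pi t)^{n/2}\Big(t\DD K_N-\frac\kappa2\,k_N\,g\Big).\]
Then $\DD K_N=Z\,\Psi^*g_E$ and $k_N=Z|\Psi|^2$. Note that $k_N>0$, since $\phi_1$ has no zeros. Everything in this section applies to metrics of Sobolev class $H^m$ with $m>n+4$.

\begin{lem}\label{GradLem}
Suppose that $g$ has a gap.
\begin{enumerate}
\item[(i)] The variation of $(4\pi t)^{n/2}Z$ in the direction $h$ is $\int\langle G_N,h\rangle d\mu$.
\item[(ii)] $\Div_\mu G_N=-\frac14(4\pi t)^{n/2}\,d\big(t\Delta k_N+2\kappa k_N\big)$.
\item[(iii)] The metric $g$ is balanced if and only if $G_N(g)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The variation of $f$ is $\frac12\tr_gh$. So the variation of $P$ is $-A_h$, where
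\begin{equation}\label{AEq}
\langle A_h\phi,\psi\rangle=\int_M\Big(t\langle h,d\phi\otimes d\psi\rangle-\frac\kappa2(\tr_gh)\,\phi\psi\Big)d\mu .
\end{equation}
The variation of $Z$ is $\Tr(K_NA_h)$, which gives (i).

For any function, $\Div_\mu(d\phi\otimes d\phi)=-(\Delta\phi)d\phi+\frac12d|d\phi|^2$. If $P\phi=b\phi$, this gives
\begin{align*}
t\Div_\mu(d\phi\otimes d\phi)&=\tfrac12d\big((\kappa f-b)\phi^2+t|d\phi|^2\big)-\tfrac\kappa2\phi^2df\\
&=-\tfrac t4\,d\Delta(\phi^2)-\tfrac\kappa2\phi^2df .
\end{align*}
Sum over $j$ and use $\Div_\mu(k_Ng)=dk_N-k_Ndf$ to obtain (ii).

If $G_N=0$, then $(t\Delta+2\kappa)k_N$ is constant by (ii). As $\kappa>0$, the function $k_N$ is constant, and it equals its mean $Z$. This proves one direction of (iii), and the other is immediate.
\end{proof}

\begin{prop}\label{EntropyProp}
Let $u:M\to S^{N-1}$ be an immersion spanning $\R^N$. Put $g=(2t/\kappa)u^*g_E$ and $B=-\log\rho$. Then $u$ is critical for $\cS_\kappa$ if and only if
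\[P(g)u=(B+c)u\]
for a constant $c$. In that case, with $w(x)=-\langle Bx,x\rangle/\kappa$, the immersion is stationary in $S^{N-1}$ for the weighted volume $\int e^{w}dV$, and $\mu$ is a constant multiple of $e^{w(u)}dV_g$.
\end{prop}
\begin{proof}
Let $\gamma=u^*g_E$ and let $\Delta'$ be its weighted Laplacian, so that $\frac\kappa2\Delta'=t\Delta$. Since $\Tr\rho=1$, the variation of \eqref{EntropyEq} along a field $v\perp u$ is
\[\int_M\langle 2Bu-\kappa\Delta'u,v\rangle\,d\mu .\]
Thus $u$ is critical if and only if
\begin{equation}\label{ELEq}
\tfrac\kappa2\Delta'u+Vu=Bu
\end{equation}
for some function $V$. Here $\Delta'u=\Delta_\gamma u+du(\nabla^\gamma f)$, the first term is normal to the image, and $\langle\Delta'u,u\rangle=n$. Pairing \eqref{ELEq} with $du$ gives $\kappa\,df=d\langle Bu,u\rangle$. Pairing it with $u$ gives $V=\langle Bu,u\rangle-\kappa n/2$. Hence $V-\kappa f$ is constant, and \eqref{ELEq} is the asserted equation. The converse is clear.

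The identity for $df$ is the statement about $\mu$. The remaining component of \eqref{ELEq} says that the mean curvature vector in the sphere is the normal part of $\nabla w$, which is weighted stationarity.
\end{proof}

In an eigenbasis of $\rho$, the coordinates of a critical point are therefore orthogonal eigenfunctions of $P$ whose squared norms are proportional to $e^{-b}$. Conversely, a balanced map $\Psi$ has $\rho=\operatorname{diag}(e^{-b_j}/Z)$, so it is critical.

\section{Heat Kernel Asymptotics}\label{AsymptoticsSection}

Let $r=r(x,y)$ be the distance function. Near the diagonal, let $\theta(x,y)$ be the Jacobian of the exponential map, and let $\bar V(x,y)$ be the mean of a function $V$ along the short geodesic from $x$ to $y$. Let $\chi$ be a cutoff equal to $1$ near the diagonal. The following is a form of the standard semiclassical heat expansion (compare \cite{BP}). We include the argument because we need uniformity in $s$.

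\begin{lem}\label{HeatLem}
There are smooth functions $a_j(s,x,y)$ such that, as $\tau\to0$, the kernel of $\exp(-\tau\Delta-sV)$ has the expansion
\begin{equation}\label{HeatEq}
(4\pi\tau)^{-n/2}e^{-r^2/4\tau}\,\chi\,\theta^{-1/2}e^{(f(x)+f(y))/2}\sum_{j\ge0}\tau^ja_j(s,x,y).
\end{equation}
That is, for each $m$ a long enough partial sum leaves an error $O(\tau^m)$ in $C^m(M\times M)$. This is uniform for $s\in[0,1]$ and for $(g,V)$ in a compact set, and it can be differentiated in any parameters on which $(g,V)$ depends smoothly. We have $a_0=e^{-s\bar V}$, and on the diagonal
\[\frac{a_1}{a_0}=\frac{\Scal}6-\frac{\Delta_gf}2-\frac{|\nabla f|^2}4+\frac s6\Delta_gV+\frac{s^2}{12}|\nabla V|^2 .\]
\end{lem}
\begin{proof}
We have $e^{-f/2}\Delta e^{f/2}=\Delta_g+W$ with $W=\frac12\Delta_gf+\frac14|\nabla f|^2$. The true kernel is annihilated by $\tau\partial_\tau+s\partial_s+\tau\Delta+sV$. Imposing this on \eqref{HeatEq} gives the transport equations
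\[(j+r\partial_r+s\partial_s+sV)a_j=-\theta^{1/2}(\Delta_g+W)\theta^{-1/2}a_{j-1},\qquad a_{-1}=0.\]
The first is solved by $a_0=e^{-s\bar V}$. The others determine $a_j/a_0$ by integration along rays in the variables $(s,\exp_y^{-1}x)$. On the diagonal $\nabla_x\bar V=\frac12\nabla V$, $\Delta_g\bar V=\frac13\Delta_gV$ and $\Delta_g\theta^{-1/2}=-\frac16\Scal$. Hence
\[(1+s\partial_s)\frac{a_1}{a_0}=\frac{\Scal}6-W+\frac s3\Delta_gV+\frac{s^2}4|\nabla V|^2\]
there, which gives the formula for $a_1$.

Let $U(\tau,s)$ be a partial sum and let $A=\tau\Delta+sV$. As $\varepsilon\to0$, $U(\varepsilon\tau,\varepsilon s)$ tends to the identity. The kernel of $(\partial_\varepsilon+A)U(\varepsilon\tau,\varepsilon s)$ is $O(\varepsilon^{-1}(\varepsilon\tau)^l)$ in $C^l$, where $l$ is as large as we like if the sum is long. For $\varepsilon\in[0,1]$ and even $l$, the operator $e^{-\varepsilon A}$ has norm $O(\tau^{-l/2})$ on $H^l$. Duhamel's formula on $0\le\varepsilon\le1$ now bounds the error. Differentiating that formula in a parameter loses only finitely many derivatives and powers of $\tau$.
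\end{proof}

\begin{proof}[Proof of Theorem \ref{LimitThm}]
We first remove the truncation. By min--max and Weyl's law, $b_j+C\asymp1+tj^{2/n}$ for a suitable constant $C$. By elliptic regularity, each $C^m$ norm of $\phi_j$ is bounded by a power of $(b_j+C)/t$. So along a semiclassical family
\begin{equation}\label{TailEq}
K_\infty-K_N=O(t^\infty)\quad\text{in }C^\infty(M\times M).
\end{equation}

Apply Lemma \ref{HeatLem} with $\tau=t$, $s=1$ and $V=\kappa f$, and write the result as $K_\infty\sim(4\pi t)^{-n/2}e^{-r^2/4t}\alpha(x,y)$. Since $\DD r^2=-2g$,
\begin{equation}\label{GAlphaEq}
G_\infty\sim\frac{1-\kappa}2\,\alpha(x,x)\,g+t\DD\alpha .
\end{equation}

Now let $\kappa=1-\lambda t/3$. The formulas for $a_0$ and $a_1$ give
\begin{equation}\label{DensityEq}
(4\pi t)^{n/2}k_\infty=1+\frac t6\big(\Scal-2\Delta_gf-|\nabla f|^2+2\lambda f\big)+O(t^2).
\end{equation}
As $\int\Delta_gf\,d\mu=-\int|\nabla f|^2d\mu$, integrating gives the expansion of $Z$. At $t=0$, with $y=\exp_xv$,
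\[\alpha=\theta^{-1/2}e^{(f(x)+f(y))/2-\bar f}=1+\tfrac1{12}(\Ric+\nabla^2f)(v,v)+O(|v|^3).\]
So $\DD\alpha=-\frac16(\Ric+\nabla^2f)+O(t)$, and \eqref{GAlphaEq} becomes
\begin{equation}\label{GExpansionEq}
G_\infty(g)\sim\sum_{j\ge1}t^jG^{(j)}(g),\qquad G^{(1)}=-\tfrac16E_\lambda .
\end{equation}
The $G^{(j)}$ are nonlinear differential operators which commute with $\mu$-preserving diffeomorphisms. Since $T(g)-g=2G_N/(\kappa(4\pi t)^{n/2}k_N)$, the expansion of $T$ follows.

Finally, suppose that $g_t\to g_0$ are balanced. The function $\alpha(x,x)$ is bounded below, so \eqref{TailEq} and \eqref{GAlphaEq} show that $\lambda_t=3(1-\kappa)/t$ is bounded. Then \eqref{GExpansionEq} gives $E_{\lambda_t}(g_t)=O(t)$. It follows that $\lambda_t$ converges to some $\lambda$, and that $E_\lambda(g_0)=0$.
\end{proof}

\section{The Linearized Operator}\label{LinearSection}

In this section $g_0$ is a soliton with constant $\lambda$, and $\kappa=1-\lambda t/3$. Let $\hat g_t$ be any family of smooth metrics, smooth in $t\ge0$, with $\hat g_0=g_0$. Let $L_t$ be the derivative of $G_\infty$ at $\hat g_t$. Differentiating \eqref{GExpansionEq} shows that for each smooth $h$
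\begin{equation}\label{StrongEq}
t^{-1}L_th\to-\tfrac16\cD h\quad\text{in }C^\infty .
\end{equation}
We need an estimate which is uniform in $h$.

We write $S^j$ for the usual symbol class $S^j_{1,0}$ and $\mathrm{Op}^j$ for the corresponding operators. Put $\hbar=\sqrt t$. If $\ell$ is bounded in $S^0$, then so is $\ell(x,\hbar\xi)$ for $0<\hbar\le1$. Given $\xi\ne0$, let $e=\xi/|\xi|_{g_0}$ and decompose a symmetric tensor as
\[h=h_\perp+(e\otimes v+v\otimes e)+c\,e\otimes e,\qquad h_\perp e=0,\quad v\perp e.\]
Define
\[F(\nu)=\int_0^1e^{-\nu s(1-s)}ds,\qquad m_-=\frac{1-F}2,\qquad m_+=\frac{1-F}2+\nu^2F''.\]
We have $F<1$ for $\nu>0$, $F''>0$, $F'(0)=-1/6$, and $F,\nu^2F''\to0$ as $\nu\to\infty$. Therefore
\begin{equation}\label{MEq}
m_\pm(\nu)\asymp\frac\nu{1+\nu}\qquad\text{for all }\nu>0 .
\end{equation}

\begin{lem}\label{SymbolLem}
Modulo a smoothing operator which is $O(\hbar^\infty)$, the operator $L_t$ is pseudodifferential, with local symbol
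\[\ell_0(x,\hbar\xi)+\hbar\,\ell_1(x,\hbar\xi)+\hbar^2\ell_2(x,\hbar\xi;\hbar).\]
The $\ell_i$ are bounded in $S^0$, we have $\ell_1(x,0)=0$, and
\begin{equation}\label{SymbolEq}
\ell_0(x,\xi)h=-m_-(|\xi|^2)\,h_\perp+m_+(|\xi|^2)\,c\,e\otimes e .
\end{equation}
\end{lem}
\begin{proof}
Let $K^s=e^{-sP}$. By Duhamel's formula and \eqref{AEq}, with inner products taken in $\hat g_t$,
\begin{multline}\label{HessianEq}
(4\pi t)^{-n/2}\int\langle L_th,h'\rangle d\mu\\
=\int_0^1\Tr\big(K^sA_hK^{1-s}A_{h'}\big)ds-\frac\kappa2\int k_\infty\langle h,h'\rangle d\mu .
\end{multline}
By \eqref{DensityEq}, the last term contributes multiplication by $-\frac12+O(t)$ to $L_t$. The first term contributes a finite sum of operators with kernels
\begin{equation}\label{ProductEq}
(4\pi t)^{n/2}\,a(x,y;t)\int_0^1(D_1K^s)(x,y)\,(D_2K^{1-s})(x,y)\,ds .
\end{equation}
Here $a$ is smooth, and each $D_i$ consists of at most one derivative $\hbar\partial_x$ and at most one derivative $\hbar\partial_y$. We treat $s\le\frac12$, as the other half is symmetric.

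Apply Lemma \ref{HeatLem} with $\tau=ts$ and $V=\kappa f$, and sum the series by Borel's lemma. Away from the diagonal \eqref{ProductEq} is $O(\hbar^\infty)$ in $C^\infty$. In a chart, after inserting cutoffs and discarding an error $O((ts)^\infty)$ in $C^\infty$,
\[K^s(x,y)=(\hbar\sqrt s)^{-n}\beta\Big(x,\frac{x-y}{\hbar\sqrt s};s,\hbar\Big).\]
The function $\beta(x,z;s,\hbar)$ is Schwartz in $z$, together with all its derivatives in $x$ and $\hbar$, uniformly for $0<s\le1$ and small $\hbar\ge0$. Take the Fourier transform in $z$. Then $D_1K^s$ is the semiclassical quantization of a sum of symbols $\xi^\gamma\sigma(x,\sqrt s\,\xi;s,\hbar)$ with $|\gamma|\le2$, where $\sigma$ is uniformly Schwartz in the same sense. Since
\[\int_0^{1/2}s^{j/2}\langle\sqrt s\,\xi\rangle^{-j-4}ds\le C\langle\xi\rangle^{-2-j},\]
we obtain for every multi-index $\delta$
\begin{equation}\label{SIntegralEq}
\int_0^{1/2}\big|\partial_\xi^\delta\big(\xi^\gamma\sigma(x,\sqrt s\,\xi;s,\hbar)\big)\big|\,ds\le C\langle\xi\rangle^{-|\delta|}.
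\end{equation}
The same holds for all derivatives in $x$ and $\hbar$.

Because $1-s\ge\frac12$, the remaining factor $(4\pi t)^{n/2}aD_2K^{1-s}$ is a uniformly Schwartz function of $(x-y)/\hbar$, depending smoothly on $x$ and $\hbar$. Multiplying by it convolves the symbol with a uniformly Schwartz function of $\xi$, and this preserves \eqref{SIntegralEq}. So the $s$-integral has a symbol in $S^0$ which is smooth in $\hbar\ge0$. The error discarded in the first factor is smoothing and $O(\hbar^\infty)$. The error in the second factor changes the symbol by $O(\hbar^\infty)$ in $S^0$. Taylor expansion in $\hbar$ gives the stated form.

At $\hbar=0$ all coefficients are frozen at $x$, and $\kappa=1$. The weights then cancel: $K^sK^{1-s}$ carries the factor $e^{2f-sf-(1-s)f}$, while $d\mu=e^{-f}dV$. So $\ell_0$ is computed from \eqref{HessianEq} on flat $\R^n$ with $f=0$ and $t=\kappa=1$. This gives
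\begin{align*}
\langle\ell_0h,h\rangle+\tfrac12|h|^2=\pi^{-n/2}\int_0^1\!\!\int_{\R^n}&e^{-s|\zeta|^2-(1-s)|\zeta+\xi|^2}\\
&\times\big(h(\zeta,\zeta+\xi)-\tfrac12\tr h\big)^2d\zeta\,ds .
\end{align*}
Substitute $\eta=\zeta+(1-s)\xi$ and put $\nu=|\xi|^2$. The exponent becomes $-|\eta|^2-\nu s(1-s)$, and the expression being squared becomes
\[\big(h(\eta,\eta)-\tfrac12\tr h\big)+(2s-1)h(\eta,\xi)-s(1-s)h(\xi,\xi).\]
These three terms are orthogonal for the Gaussian measure $\pi^{-n/2}e^{-|\eta|^2}d\eta$. The right side is therefore
\[\int_0^1e^{-\nu s(1-s)}\Big(\tfrac12|h|^2+\tfrac\nu2(2s-1)^2|he|^2+\nu^2s^2(1-s)^2c^2\Big)ds .\]
Integrating the $s$-derivative of $(2s-1)e^{-\nu s(1-s)}$ over $[0,1]$ shows that
\[\frac\nu2\int_0^1(2s-1)^2e^{-\nu s(1-s)}ds=1-F(\nu).\]
Hence $\langle\ell_0h,h\rangle=(1-F)\big(|he|^2-\frac12|h|^2\big)+\nu^2F''c^2$. Now $|h|^2=|h_\perp|^2+2|v|^2+c^2$ and $|he|^2=|v|^2+c^2$, and \eqref{SymbolEq} follows.

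In particular $\ell_0$ vanishes to second order at $\xi=0$. For smooth $h$ we thus have $L_th=\hbar\,\ell_1(x,0)h+O(\hbar^2)$. By \eqref{StrongEq}, $\ell_1(x,0)=0$.
\end{proof}

The kernel of $\ell_0$ consists of the tensors $e\otimes v+v\otimes e$, which are the gauge directions. We now remove them. Let $\Pi$ be the orthogonal projection onto $\cO^\perp$ in $L^2(g_0,\mu)$, and write $\|\cdot\|_m$ for the $H^m$ norm.

\begin{lem}\label{GaugeLem}
The projection $\Pi$ lies in $\mathrm{Op}^0$, with principal symbol $\pi h=h_\perp+c\,e\otimes e$. If $h\in H^m$ with $m\ge0$ and $\Pi h=0$, then $h=\Lie_Yg_0$ for some $Y\in H^{m+1}$ with $\Div_\mu Y=0$ and $\|Y\|_1\le C\|h\|_0$.
\end{lem}
\begin{proof}
The orthogonal projection $\Pi_0=1-\nabla\Delta^{-1}\nabla^*$ onto divergence-free vector fields lies in $\mathrm{Op}^0$, and its symbol projects onto $\xi^\perp$. Put $JX=\Lie_{\Pi_0X}g_0$. The operator $J^*J+(1-\Pi_0)(1+\nabla^*\nabla)(1-\Pi_0)$ is elliptic, is self-adjoint, and commutes with $\Pi_0$. Let $R_0\in\mathrm{Op}^{-2}$ be its inverse on the orthogonal complement of its kernel, extended by zero. Then $1-\Pi=JR_0J^*$, and we may take $Y=R_0J^*h$.
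\end{proof}

\begin{prop}\label{InverseProp}
Suppose that $g_0$ is nondegenerate. Then $\cD:\Pi H^{m+2}\to\Pi H^m$ is invertible for every $m$. For every $m$ and all sufficiently small $t$, the operator $\Pi L_t\Pi$ is invertible on $\Pi H^m$, with inverse of norm at most $C_m/t$.
\end{prop}
\begin{proof}
Let $D=\Pi\nabla^*\nabla\Pi+(1-\Pi)\nabla^*\nabla(1-\Pi)$. It is non-negative, commutes with $\Pi$, and has principal symbol $|\xi|^2$. Define
\begin{align*}
Q_t&=(t^{-1}+D)\,\Pi L_t\Pi+(1+D)(1-\Pi),\\
Q_0&=-\tfrac16\cD+(1+D)(1-\Pi).
\end{align*}
By \eqref{StrongEq}, $Q_th\to Q_0h$ in $C^\infty$ for smooth $h$. The principal symbol of $\cD$ is $h\mapsto\frac12|\xi|^2(h_\perp-c\,e\otimes e)$. So $Q_0$ is elliptic and self-adjoint. It is injective by nondegeneracy, hence invertible, and this proves the first assertion.

Since $\ell_0$ vanishes to second order at $\xi=0$ and $\ell_1$ to first order, the symbols $t^{-1}\ell_0(x,\hbar\xi)$ and $\hbar^{-1}\ell_1(x,\hbar\xi)$ are bounded in $S^2$ and $S^1$ respectively. It follows that $Q_t$ is bounded in $\mathrm{Op}^2$. Up to a bounded family in $\mathrm{Op}^1$, and $\hbar$ times a bounded family in $\mathrm{Op}^2$, its symbol is
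\[q_t=(t^{-1}+|\xi|^2)\,\ell_0(x,\hbar\xi)+|\xi|^2(1-\pi).\]
This is a symmetric matrix with eigenvalues
\[|\xi|^2\quad\text{and}\quad\pm|\xi|^2\,\frac{1+\nu}\nu\,m_\pm(\nu),\qquad\nu=t|\xi|^2 .\]
By \eqref{MEq}, $q_t^{-1}$ is bounded in $S^{-2}$ on $|\xi|\ge1$. The usual parametrix argument gives, for each real $m$ and all small $t$,
\begin{equation}\label{AprioriEq}
\|h\|_m\le C\big(\|Q_th\|_{m-2}+\|h\|_{m-1}\big).
\end{equation}
The same estimate holds for $Q_t^*$.

We claim that the last term can be dropped when $t$ is small. If not, there are $t_j\to0$ and $\|h_j\|_m=1$ with $\|Q_{t_j}h_j\|_{m-2}\to0$. A subsequence converges in $H^{m-1}$ to some $h$, which is nonzero by \eqref{AprioriEq}. By uniform boundedness and density, $Q_{t_j}h_j\to Q_0h$ in $H^{m-3}$. So $Q_0h=0$, a contradiction. The same argument applies to $Q_t^*$, since $\langle h_j,Q_{t_j}h'\rangle\to\langle h,Q_0h'\rangle$ for smooth $h'$.

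Thus $Q_t:H^m\to H^{m-2}$ has a uniformly bounded inverse. As $Q_t$ commutes with $\Pi$, the inverse of $\Pi L_t\Pi$ on $\Pi H^m$ is $Q_t^{-1}(t^{-1}+D)$.
\end{proof}

\section{Construction of Balanced Metrics}\label{ExistSection}

Let $g_0$, $\kappa$ and $\omega$ be as in Theorem \ref{ExistThm}.

\begin{lem}\label{FormalLem}
There is a family of smooth metrics $\hat g_t$, smooth in $t\ge0$, such that $\hat g_0=g_0$, $\Pi(\hat g_t-g_0)=\hat g_t-g_0$, and $\Pi G_\infty(\hat g_t)=O(t^\infty)$ in $C^\infty$.
\end{lem}
\begin{proof}
Substitute $g_0+\sum_{j\ge1}t^jh_j$, with $\Pi h_j=h_j$, into \eqref{GExpansionEq} and apply $\Pi$. The coefficient of $t$ vanishes because $g_0$ is a soliton. The coefficient of $t^{j+1}$ is $-\frac16\cD h_j$ plus a smooth tensor depending on $h_1,\dots,h_{j-1}$. By Proposition \ref{InverseProp} we can solve for each $h_j$ in turn. Sum the series by Borel's lemma.
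\end{proof}

Put $\hat P=P(\hat g_t)$. It has $O((\omega/t)^{n/2})=O(t^{-n})$ eigenvalues below $\omega+2$. We can therefore choose $\Lambda\in[\omega,\omega+1]$ at distance at least $c\,t^n$ from its spectrum. Let $N$ be the number of eigenvalues of $\hat P$ below $\Lambda$. Then $N\asymp(\omega/t)^{n/2}$, so the levels $(t,\kappa,N)$ are semiclassical.

Fix an integer $m>n+4$.

\begin{lem}\label{NonlinearLem}
There is an exponent $p=p(m)$ such that the following holds for small $t$ on the ball $\|g-\hat g_t\|_m\le t^p$. Every metric in the ball has a gap at $N$. The maps $G_N$ and $G_\infty$ are smooth maps from the ball to $H^m$, and the second derivative of $G_N$ has norm at most $t^{-p}$. The difference $G_\infty-G_N$ and its first derivative are $O(t^\infty)$. The kernel $K_N$ depends on $g$ with Lipschitz constant $t^{-p}$ in $C^2(M)\hat\otimes C^2(M)$, and $K_\infty-K_N$ is $O(t^\infty)$ in that space.
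\end{lem}
\begin{proof}
Here $\hat\otimes$ is the projective tensor product. Say that a quantity is \emph{polynomially bounded} if it is at most a power of $1/t$ depending only on $m$ and $n$.

Choose $C_0$ with $\hat P+C_0\ge2$. Let $\Gamma_1$ be the boundary of the square with diagonal $[1-C_0,\Lambda]$. Let $\Gamma_2$ consist of the two rays leaving $\Lambda$ at angles $\pm\pi/4$. By the choice of $\Lambda$ and the spectral theorem, $(z-\hat P)^{-1}:H^{-1}\to H^1$ is polynomially bounded, uniformly for $z\in\Gamma_1\cup\Gamma_2$. By elliptic regularity, so is $(\hat P+C_0)^{-1}:H^{j-1}\to H^{j+1}$ for $0\le j\le m$.

Now allow $g$ to be a complex symmetric tensor near $\hat g_t$ in $H^m$. The operator $P=P(g)$ depends holomorphically on $g$, and
\[\|P-\hat P\|_{H^{j+1}\to H^{j-1}}\le C\|g-\hat g_t\|_m,\qquad0\le j\le m.\]
By Neumann series, the preceding bounds persist on a complex ball whose radius is a power of $t$. In particular, for real $g$ in this ball $\Lambda$ is not an eigenvalue, and by continuity exactly $N$ eigenvalues lie below it.

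Put $R=(P+C_0)^{-1}$. Then $R^m:L^2\to H^{m+1}$ is polynomially bounded. Since $m+1>n$, so is the trace norm of $R^m$ on $L^2$. With the appropriate orientations, define
\[Y_i=\frac1{2\pi\sqrt{-1}}\int_{\Gamma_i}(z+C_0)^{3m}e^{-z}(z-P)^{-1}dz,\qquad i=1,2.\]
The $L^2$ operator norms of $Y_1$ and of $e^{\omega}Y_2$ are polynomially bounded. For real $g$,
\[K_N=R^m(R^mY_1)R^m,\qquad K_\infty-K_N=R^m(R^mY_2)R^m .\]
The middle factors are of trace class, and $R$ equals its transpose. So these formulas define holomorphic maps from the complex ball to $H^{m+1}\hat\otimes H^{m+1}$. The first is polynomially bounded. The second is $O(t^\infty)$, because $e^{-\omega}=O(t^\infty)$.

As $H^m$ is an algebra, $\DD$ and restriction to the diagonal are bounded maps from $H^{m+1}\hat\otimes H^{m+1}$ to $H^m$. Also $H^{m+1}\subset C^2$. All the claims follow from Cauchy's estimates on the ball of half the radius.
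\end{proof}

\begin{proof}[Proof of Theorem \ref{ExistThm}]
\emph{Step 1: the projected equation.}
For $h\in\Pi H^m$ put $\Phi(h)=\Pi G_N(\hat g_t+h)$. By Lemmas \ref{FormalLem} and \ref{NonlinearLem}, both $\Phi(0)$ and $\Phi'(0)-\Pi L_t\Pi$ are $O(t^\infty)$. Proposition \ref{InverseProp} then gives $\|\Phi'(0)^{-1}\|\le C/t$. Since $\|\Phi''\|\le Ct^{-p}$, the map
\[h\mapsto h-\Phi'(0)^{-1}\Phi(h)\]
is a contraction of the ball $\|h\|_m\le t^{p+2}$ for small $t$. So $\Phi$ has exactly one zero $h_t$ in this ball, and $\|h_t\|_m=O(t^\infty)$. Put $g=\hat g_t+h_t$.

\emph{Step 2: the full equation.}
Let $G=G_N(g)$. Since $\Pi G=0$, Lemma \ref{GaugeLem} gives $G=\Lie_Yg_0$ with $\Div_\mu Y=0$ and $\|Y\|_1\le C\|G\|_0$. By Lemma \ref{GradLem}(ii), the form $\Div_\mu G$ is exact, so it is orthogonal to $Y$. Therefore
\[0=\int_M\langle G,\Lie_Yg\rangle_g\,d\mu\ \ge\ \big(1-C\|g-g_0\|_{C^1}\big)\|G\|_0^2 .\]
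For small $t$ this forces $G=0$. By Lemma \ref{GradLem}(iii), $g$ is balanced.

\emph{Step 3: injectivity.}
By Lemma \ref{NonlinearLem}, $K_N(g)-K_\infty(\hat g_t)$ is $O(t^\infty)$ in $C^2\hat\otimes C^2$. Lemma \ref{HeatLem} then gives
\[\langle\Psi(x),\Psi(y)\rangle=e^{-r(x,y)^2/4t}+O(\sqrt t),\qquad|\nabla^2\Psi|\le C/t,\]
where $r$ and $\nabla$ refer to $\hat g_t$. Also $|d\Psi(v)|\ge c\,t^{-1/2}|v|$, because $g$ is balanced. By Taylor's formula there is a fixed $\delta>0$ such that $\Psi(x)\neq\Psi(y)$ whenever $0<r\le\delta\sqrt t$. If $r\ge\delta\sqrt t$ and $t$ is small, then $\langle\Psi(x),\Psi(y)\rangle<1$. So $\Psi$ is an embedding.

\emph{Step 4: smoothness.}
So far $g$ is only of class $H^m$. By Proposition \ref{EntropyProp}, $\Sigma=\Psi(M)$ is a $C^3$ submanifold of the sphere which is stationary for a smooth weight. Written locally as a graph, it solves a quasilinear elliptic system with smooth coefficients, so it is smooth. By the same proposition $\Psi_*\mu$ is a smooth measure on $\Sigma$.

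Approximate $\Psi:M\to\Sigma$ in $H^{m+1}$ by a smooth diffeomorphism, and correct the measure by Moser's method \cite{Moser}. This gives a smooth diffeomorphism $\Psi':M\to\Sigma$ with $\Psi'_*\mu=\Psi_*\mu$, as close to $\Psi$ in $C^{m-n}$ as we wish. The smooth metric $(2t/\kappa)\Psi'^*g_E$ is the pullback of $g$ by a $\mu$-preserving diffeomorphism. It is therefore balanced, with embedding $\Psi'$. For small $t$ we may take it to be within $t$ of $\hat g_t$ in $C^{m-n-1}$.

The choices of $\hat g_t$ and $N$ did not depend on $m$. Letting $m=m(t)$ tend to infinity slowly enough, we obtain metrics $g_t$ satisfying (i) and (ii).

\emph{Step 5: uniqueness.}
Fix $m$ and $p$ as above, and let $g_t'\to g_0$ be balanced of the same levels. Let $q>p+2$ be an integer. Let $l\ge2$ bound the orders of $G^{(1)},\dots,G^{(q)}$, and put $m'=m+(q+1)l$.

The $\mu$-preserving diffeomorphisms of class $H^{m'+1}$ form a Hilbert manifold, whose tangent space at the identity consists of the divergence-free fields \cite{EM}. For such $\varphi$, and for $g'\in H^{m'+2}$, the map
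\[(\varphi,g')\mapsto(1-\Pi)(\varphi^*g'-g_0)\in(1-\Pi)H^{m'}\]
is $C^1$. By Lemma \ref{GaugeLem}, its derivative in $\varphi$ at $(\mathrm{id},g_0)$ is onto. The implicit function theorem gives $\varphi_t\to\mathrm{id}$ such that $h=\varphi_t^*g_t'-\hat g_t$ satisfies $\Pi h=h$ and $\|h\|_{m'}\to0$.

By \eqref{TailEq} and \eqref{GExpansionEq}, $\sum_{j\le q}t^{j-1}G^{(j)}(g_t')=O(t^q)$ in $C^\infty$. Pull this back by $\varphi_t$, apply $\Pi$, and subtract the corresponding equation for $\hat g_t$. For $m\le i\le m'-l$,
\[\big\|G^{(1)}(\hat g_t+h)-G^{(1)}(\hat g_t)+\tfrac16\cD h\big\|_i=o(1)\|h\|_{i+2}.\]
Since $\cD$ is invertible on the range of $\Pi$, we obtain
\[\|h\|_{i+2}\le Ct\|h\|_{i+l}+Ct^q .\]
Applying this $q$ times gives $\|h\|_m=O(t^q)$. So $h$ lies in the ball of Step 1. As $\Phi(h)=0$, we conclude that $h=h_t$.

The same argument applies to $g_t$. Hence $g_t$ and $g_t'$ differ by a $\mu$-preserving diffeomorphism of class $H^{m'+1}$. It is an isometry between smooth metrics, so it is smooth.
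\end{proof}

\section{The $T$ Map}\label{TSection}

The monotonicity of $Z$ comes from the Gibbs variational principle and the inequality $x-1\ge\log x$.

\begin{proof}[Proof of Theorem \ref{MonoThm}]
Let $P=P(g)$ and $P'=P(g')$, and let $b_j,\phi_j$ be the eigenvalues and eigenfunctions of $P$. Let $P''$ be the compression of $P'$ to the span of $\phi_1,\dots,\phi_N$. By min--max and then Jensen's inequality,
\[Z(g')\ge\Tr e^{-P''}\ge\sum_{j\le N}e^{-\langle P'\phi_j,\phi_j\rangle}.\]
Put $p_j=e^{-b_j}/Z(g)$. By the concavity of the logarithm,
\begin{align*}
\log\frac{Z(g')}{Z(g)}&\ge\sum_{j\le N}p_j\langle(P-P')\phi_j,\phi_j\rangle\\
&=\int_M\Big(t(\tr_g-\tr_{g'})\Psi^*g_E+\kappa(f_g-f_{g'})|\Psi|^2\Big)d\mu .
\end{align*}
Substituting $\Psi^*g_E=(\kappa/2t)|\Psi|^2g'$ and $f_{g'}-f_g=\frac12\log\det_gg'$ gives the first inequality.

The integrand in the theorem is non-negative, and it vanishes only where $g'=g$. So $Z(g')=Z(g)$ if and only if $T(g)=g$. This is the equation $G_N(g)=0$, and Lemma \ref{GradLem}(iii) completes the proof.
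\end{proof}

\section{Einstein Manifolds}\label{EinsteinSection}

Let $\Ric(g_0)=\lambda g_0$ and let $\mu$ be the normalized volume. Write $\Ric'$ for the linearization of the Ricci tensor. An \emph{infinitesimal Einstein deformation} is a trace-free, divergence-free solution of $\Ric'(h)=\lambda h$.

\begin{cor}\label{EinsteinCor}
Suppose that $\lambda\ne0$, that $2\lambda$ is not an eigenvalue of $\Delta_{g_0}$, and that $g_0$ has no nonzero infinitesimal Einstein deformation. Then $g_0$ is a $C^\infty$ limit of balanced metrics, as in Theorem \ref{ExistThm}. This applies to every Einstein metric of negative sectional curvature in dimension $n\ge3$.
\end{cor}
\begin{proof}
We check nondegeneracy. Suppose that $\cD h=0$ and put $\psi=\frac12\tr h$. Then
\[\Ric'(h)-\lambda h+\nabla^2\psi=0.\]
By the Bianchi identity, the operator $\Div-\frac12d\tr$ annihilates $\Ric'(h)-\lambda h$. It sends $\nabla^2\psi$ to $-\frac12d(\Delta\psi-2\lambda\psi)$. Hence $\psi$ is constant, and $\Ric'(h)=\lambda h$. The trace of $\Ric'(h)$ is a divergence and $\lambda\neq0$, so $\psi=0$.

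Write $h=\Lie_Xg_0+h_0$ with $\Div h_0=0$. Then $\Ric'(h_0)=\lambda h_0$ and $\int\tr h_0\,d\mu=0$. By a theorem of Berger and Ebin \cite[Theorem 12.30]{Besse}, such a tensor is trace-free. So $h_0=0$ by hypothesis. Thus $h=\Lie_Xg_0$ with $\Div X=\psi=0$, that is, $h\in\cO$.

If the sectional curvature is negative, then $\lambda<0$. For $n\ge3$, Koiso proved that such a metric has no nonzero infinitesimal Einstein deformation \cite{Koiso}; see also \cite[Chapter 12]{Besse}.
\end{proof}

The corollary covers closed real hyperbolic manifolds of dimension at least three, closed complex hyperbolic manifolds of complex dimension at least two, and the four-manifolds of Fine and Premoselli \cite{FP}, which carry no locally homogeneous metric. None of these has a continuous group of isometries, so the exact embeddings of Theorem \ref{ExistThm} lie outside the reach of Takahashi's construction.

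\begin{thebibliography}{99}

\bibitem{BP} C. B\"ar and F. Pf\"affle, \emph{Asymptotic heat kernel expansion in the semi-classical limit}, Comm. Math. Phys. \textbf{294} (2010), 731--744.

\bibitem{BBG} P. B\'erard, G. Besson and S. Gallot, \emph{Embedding Riemannian manifolds by their heat kernel}, Geom. Funct. Anal. \textbf{4} (1994), 373--398.

\bibitem{BW} R. Berman and D. Witt Nystr\"om, \emph{Complex optimal transport and the pluripotential theory of K\"ahler--Ricci solitons}, arXiv:1401.8264.

\bibitem{Besse} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{CC} A. Chamseddine and A. Connes, \emph{The spectral action principle}, Comm. Math. Phys. \textbf{186} (1997), 731--750.

\bibitem{Donaldson1} S. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. \textbf{59} (2001), 479--522.

\bibitem{Donaldson2} S. Donaldson, \emph{Some numerical results in complex differential geometry}, Pure Appl. Math. Q. \textbf{5} (2009), 571--618.

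\bibitem{EM} D. Ebin and J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

\bibitem{EI} A. El Soufi and S. Ilias, \emph{Critical metrics of the trace of the heat kernel on a compact manifold}, J. Math. Pures Appl. \textbf{81} (2002), 1053--1070.

\bibitem{FIN} M. Feldman, T. Ilmanen and L. Ni, \emph{Entropy and reduced distance for Ricci expanders}, J. Geom. Anal. \textbf{15} (2005), 49--62.

\bibitem{FP} J. Fine and B. Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. \textbf{33} (2020), 991--1038.

\bibitem{GM} N. Gigli and C. Mantegazza, \emph{A flow tangent to the Ricci flow via heat kernels and mass transport}, Adv. Math. \textbf{250} (2014), 74--104.

\bibitem{Hisamoto} T. Hisamoto, \emph{Quantization of the K\"ahler--Ricci flow and optimal destabilizer for a Fano manifold}, arXiv:2401.01153.

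\bibitem{Ioos} L. Ioos, \emph{Balanced metrics for K\"ahler--Ricci solitons and quantized Futaki invariants}, arXiv:2101.10974.

\bibitem{Koiso} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. \textbf{15} (1978), 419--433.

\bibitem{Lin} C. Lin, \emph{The functional determinant and the partition function in geometric flows}, arXiv:1311.5296.

\bibitem{Moser} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Potash} E. Potash, \emph{Euclidean embeddings and Riemannian Bergman metrics}, arXiv preprint, October 2013.

\bibitem{Takahashi} T. Takahashi, \emph{Minimal immersions of Riemannian manifolds}, J. Math. Soc. Japan \textbf{18} (1966), 380--385.

\bibitem{WangZhu} X. Wang and K. Zhu, \emph{Isometric embeddings via heat kernel}, J. Differential Geom. \textbf{99} (2015), 497--538.

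\bibitem{Zelditch} S. Zelditch, \emph{Real and complex zeros of Riemannian random waves}, Contemp. Math. \textbf{484} (2009), 321--342.

\end{thebibliography}

\end{document}
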